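\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Cw}{{\mathcal C}_w}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{main}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Rate of Escape]{The Rate of Escape in Outer Symplectic Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast an orbit of the outer billiard about a smooth, positively curved convex body in $\RR^{2n}$, $n\geq 2$, can go to infinity. For a real-analytic body the distance after $k$ steps is $O(\log k)$, and there are real-analytic bodies close to a ball with an orbit whose distance is comparable to $\log k$. In the Gevrey class of order $\alpha$ the sharp rate is $(\log k)^\alpha$. For $C^\infty$ bodies it is $k^{o(1)}$, and every such rate is exceeded by some example. The best previous bound was $O(\sqrt k)$. The proofs treat the square of the billiard map as an asymptotic diffeomorphism.

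\smallskip\noindent
{\bf Keywords.} Outer billiards, asymptotic diffeomorphisms, asymptotic expansions, adiabatic invariants, Arnold diffusion.
\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

The outer billiard about a convex table was put forward by Moser \cite{Mo} as a model for the stability problem of celestial mechanics. In the plane, KAM curves confine every orbit when the table is smooth and positively curved \cite{Mo}, \cite{Do}. Unbounded orbits were found for a kite by Schwartz \cite{Sc}, for the half-disk by Dolgopyat \& Fayad \cite{DF}, and for $C^1$-generic centrally symmetric tables by Sorrentino \cite{So}. Tabachnikov \cite{Ta} extended the system to $\RR^{2n}=\CC^n$. If $h$ is the support function of the table and $J$ is multiplication by $i$, the billiard map $T$ is given by
\begin{equation}\label{def:T}
T\big(\nabla h(\xi)-J\xi\big)=\nabla h(\xi)+J\xi,\qquad \xi\neq 0.
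\end{equation}
For $n\geq 2$ invariant tori do not separate the space, so one is led to ask how fast an orbit can escape. Albers, Chavez Caliz \& Tabachnikov \cite{ACT} proved that
\begin{equation}\label{ACT}
|T^kx|=O(\sqrt k\,),
\end{equation}
and stated that they expect the true rate to be substantially smaller.

In this paper we find the true rate. We start from an idea that McOwen \& Topalov \cite{MT} developed for fluid dynamics: maps of the form
\begin{equation}\label{asymptotic}
x\mapsto x+a_0(\theta)+\frac{a_1(\theta)}{r}+\cdots+\frac{a_N(\theta)}{r^N}+o(r^{-N}),\qquad r=|x|,\ \theta=x/r,
\end{equation}
can be composed and inverted without leaving this class. They call such maps {\it asymptotic diffeomorphisms}. We shall see that $T^2$ is a product of four of them. Its formal logarithm provides an almost conserved quantity, which limits the speed of every orbit. The leading term $a_0$ provides a flow at infinity, whose homoclinic orbits we use to reach that speed.

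In Section 1 we measure the regularity of a table by a {\it weight} $w$: the table is of class $\Cw$ if, on the unit sphere, $h$ is within $Ce^{-cw(N)}$ of a polynomial of degree $N$, for every $N$. The weight $w(t)=t$ gives the real-analytic tables, $w(t)=t^{1/\alpha}$ gives the Gevrey class of order $\alpha$, and every smooth table is in some $\Cw$. In Section 2 we estimate the asymptotic expansion of $T^2$ and of its logarithm, and in Section 3 we deduce an upper bound for the speed. In Section 4 we construct tables for which this bound is attained; the two propositions on which the construction rests are proved in Sections 5 and 6. Our main result is as follows.

\begin{main}
Let $n\geq 2$ and let $w$ be a weight.
\begin{enumerate}
\item[(a)] For every table of class $\Cw$ in $\RR^{2n}$ there is a constant $C$ such that each orbit satisfies $w(|T^kx|)\leq C\log k$ for all large $k$.
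\item[(b)] There are tables of class $\Cw$ in $\RR^{2n}$, arbitrarily $C^\infty$-close to a ball, that have an orbit with $w(|T^kx|)\geq c\log k$ for some $c>0$ and all large $k$.
\end{enumerate}
\end{main}

For real-analytic tables, then, (\ref{ACT}) improves to $O(\log k)$, and there are examples with
\[
c\log k\leq |T^kx|\leq C\log k .
\]
In the Gevrey class the same holds with $(\log k)^\alpha$. For $C^\infty$ tables $|T^kx|\leq k^{o(1)}$, and no better general bound exists (Corollary \ref{co:smooth}). We also show that the escaping orbits of a smooth table have measure zero (Corollary \ref{co:measure}). We do not determine the sharp exponent for tables of finite smoothness.

Several of our tools come from the theory of nearly integrable systems. The term $a_0$ was identified in \cite{ACT}. Exponentially accurate interpolation of a near-identity map by a flow is due to Neishtadt \cite{Ne} and Benettin \& Giorgilli \cite{BG}, and the use of finite differences for this purpose to Gelfreich \& Vieiro \cite{GV}. Part (a) adapts these methods, and most of the work lies in part (b). There we use the mechanism of Arnold \cite{Ar}, including his device of perturbations that vanish on an invariant cylinder; the scattering map of Delshams, de la Llave \& Seara \cite{DLS}; and a shadowing argument in the spirit of \cite{ZG}, \cite{GT}. The closest relative of (b) that we know is the theorem of Clarke \& Turaev \cite{CT} on orbits approaching the boundary of an analytic inner billiard, which does not concern the rate. For the speed of Arnold diffusion over a bounded range of actions, see Marco \& Sauzin \cite{MS} and Zhang \cite{Z}. What (b) requires in addition is a lower bound for the splitting of separatrices, which is exponentially small in the analytic case, at {\it every} large radius for one fixed table. We obtain it by choosing the table at random.

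\section{Classes of Convex Tables in $\RR^{2n}$}

Throughout, $n\geq 2$. A {\it table} is a compact convex body, containing the origin in its interior, whose boundary is smooth and has positive curvature. Its support function $h$ is smooth away from $0$ and positively homogeneous of degree one. The maps $\xi\mapsto\nabla h(\xi)\pm J\xi$ are diffeomorphisms of $\RR^{2n}\backslash\{0\}$ onto the exterior of the table \cite{Ta}, \cite{ACT}, so (\ref{def:T}) defines a diffeomorphism $T$ of the exterior. It preserves the form $\om(u,v)=\langle u,Jv\rangle$.

Norms of homogeneous functions are taken on the unit sphere. We say that such a function has {\it order at most $N$} if its restriction to the sphere is a polynomial of degree at most $N$. A homogeneous function of degree one that is $C^2$-close to $|x|/2$ is the support function of a table.

\begin{definition}
A {\rm weight} is a nondecreasing function $w:[1,\infty)\to(0,\infty)$ such that $w(t)/t$ is nonincreasing and $w(t)/\log t\to\infty$. A table is of {\rm class $\Cw$} if there are $C,c>0$ such that, for every $N\geq1$, the function $h$ is uniformly within $Ce^{-cw(N)}$ of a function of order at most $N$.
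\end{definition}

\noindent
We put $w(t)=w(1)$ for $t<1$. Note that $w(at)\leq aw(t)$ for $a\geq 1$. The weights $t$ and $t^{1/\alpha}$, $\alpha>1$, give the analytic and Gevrey classes, because these classes are characterized by the corresponding decay of the expansion in spherical harmonics \cite{DR}.

Let $\Sigma$ be a closed spherical shell centered at $0$, and let $\Sigma(\delta)$ be its $\delta$-neighborhood in the complexification $\CC^{2n}$ of $\RR^{2n}$. The following two lemmas are proved in Appendix \ref{A}.

\begin{lemma}\label{le:weights}
If $v:[1,\infty)\to[1,\infty]$ and $v(t)/\log t\to\infty$, then there is a weight $w$ with $w(t)/v(t)\to0$.
\end{lemma}

\begin{lemma}\label{le:approx}
\begin{enumerate}
\item[(a)] Let $h$ be of class $\Cw$. There are $\kappa,c,M>0$ with the following property. For $R\geq1$ and $\delta=\kappa w(R)/R$ there is a real homogeneous function $g$ of degree one that extends holomorphically to $\Sigma(\delta)$, satisfies $|\nabla g|,|D^2g|\leq M$ there, and obeys
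\[
\|h-g\|_{C^2}\leq Me^{-cw(R)}.
\]
\item[(b)] If $P_j$ has order at most $A2^j$ and $\|P_j\|_{C^0}\leq C2^{Cj}e^{-w(2^j)}$, then $\sum_j P_j$ converges in $C^\infty$ and has the approximation property that defines $\Cw$.
\end{enumerate}
\end{lemma}

\section{The Billiard Map as an Asymptotic Diffeomorphism}

Let $S=T^2$ and $S_\mu(x)=\mu S(x/\mu)$; this is the square of the billiard map for the support function $\mu h$. Introduce
\[
\phi_\pm(x)=x+\mu\nabla h(\mp Jx),\qquad \widetilde\phi_\pm(x)=-\phi_\pm(-x).
\]
By (\ref{def:T}) that billiard map is $\phi_+\circ(-Id)\circ\phi_-^{-1}$, so
\begin{equation}\label{word}
S_\mu=\phi_+\circ\widetilde\phi_-^{\,-1}\circ\widetilde\phi_+\circ\phi_-^{-1}.
\end{equation}
Near infinity, the four maps $\phi_\pm,\widetilde\phi_\pm$ have the form (\ref{asymptotic}) with a single term. The group property of \cite{MT} therefore gives an expansion (\ref{asymptotic}) of $S$ to every order. Since $S(x)=rS_{1/r}(\theta)$, this expansion is the Taylor expansion of $S_\mu$ at $\mu=0$. From (\ref{word}) we find
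\begin{equation}\label{H1}
S_\mu=Id-\mu J\nabla H_1+O(\mu^2),\qquad H_1(x)=2h(Jx)+2h(-Jx).
\end{equation}
The function $H_1$ is a norm. We shall let the number of terms in the expansion grow with $r$, so we need estimates for the coefficients.

In the next two lemmas, $S_\mu$ and $H_1$ are formed from a function $g$ in place of $h$. We assume that $g$ is real on real points, homogeneous of degree one, and holomorphic on $\Sigma(\delta)$ with $|\nabla g|,|D^2g|\leq M$, where $\delta$ is small. Constants depend only on $M$ and $\Sigma$.

\begin{lemma}\label{le:S}
There is $C_0$ such that, for complex $|\mu|\leq\delta/(4C_0)$, the map $S_\mu$ is defined and symplectic on $\Sigma(\delta/2)$, is holomorphic in $(x,\mu)$, and satisfies $|S_\mu-Id|\leq C_0|\mu|$.
\end{lemma}

\noindent
{\bf Proof.} The two inverses in (\ref{word}) are found by the contraction principle, and each factor moves points by at most $M|\mu|$. Since $D^2g$ is symmetric, the maps $\xi\mapsto\mu\nabla g(\xi)\pm J\xi$ pull $\om$ back to the same form. Hence $S_\mu$ is symplectic. \hfill$\Box$

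\begin{lemma}\label{le:log}
There are holomorphic functions $H_2,H_3,\dots$ on $\Sigma(\delta/4)$, real on real points, such that the formal series $\sum_{k\geq1}\mu^kH_k$ is invariant under $S_\mu$ and
\begin{equation}\label{Hk}
|H_k|+|\nabla H_k|\leq C\delta\,(C_1k/\delta)^k\qquad\hbox{for all }k\geq1,
\end{equation}
where $C_1\geq C_0$.
\end{lemma}

\noindent
{\bf Proof.} The operator $Uf=f\circ S_\mu$ is an automorphism of the algebra of formal power series in $\mu$ with holomorphic coefficients, and $U-1=O(\mu)$. Therefore
\[
\log U=\sum_{i\geq1}\frac{(-1)^{i-1}}{i}(U-1)^i
\]
is a derivation, that is, a formal vector field $X=\sum_{k\geq1}\mu^kX_k$. To each order in $\mu$, the flow of $X$ is polynomial in time. It preserves $\om$ at integer times, and hence at all times. Thus each $X_k$ is symplectic. As $n\geq2$, the set $\Sigma(\delta/4)$ is simply connected, so $X_k=-J\nabla H_k$. By (\ref{H1}) we may take for $H_1$ the function already so named, and we normalize the others to vanish at a fixed real point. The series $\sum\mu^kH_k$ is annihilated by $X$, so it is fixed by $U$.

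Next, $X_k$ is the coefficient of $\mu^k$ in
\[
Y_k=\sum_{i=1}^k\frac{(-1)^{i-1}}{i}\sum_{l=0}^i(-1)^{i-l}\binom il\,(S_\mu^l-Id).
\]
For $|\mu|\leq\delta/(4C_0k)$, the iterates $S_\mu^l$ with $l\leq k$ are defined on $\Sigma(\delta/4)$ and move points by at most $\delta/4$. So $|Y_k|\leq2^k\delta$, and Cauchy's inequality gives $|X_k|\leq\delta(8C_0k/\delta)^k$. Integration along paths of bounded length yields (\ref{Hk}). \hfill$\Box$

\section{Application to the Upper Bound}

We return to a table of class $\Cw$, and choose $\Sigma$ to contain $\{1\leq H_1\leq5\}$ in its interior.

\begin{proposition}\label{pr:invariant}
There is $c>0$ and, for large $R$, a smooth function $E_R$ on $\Sigma$ such that $E_R\to H_1$ in $C^1$ as $R\to\infty$ and
\[
|E_R\circ S_{1/R}-E_R|\leq e^{-cw(R)}\qquad\hbox{on }\{1\leq H_1\leq5\}.
\]
\end{proposition}

\noindent
{\bf Proof.} Take $g$ and $\delta=\kappa w(R)/R$ from Lemma \ref{le:approx}(a). We first work with $g$. Let
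\[
m=\lfloor\delta R/(12C_1)\rfloor,\qquad \mu_m=\delta/(4C_1m),\qquad H_\mu^{(m)}=\sum_{k=1}^m\mu^kH_k.
\]
Then $m$ is comparable to $w(R)$, and $1/R\leq\mu_m/3$. For $|\mu|\leq\mu_m$ and $k\leq m$ we have $C_1k|\mu|/\delta\leq1/4$, so $H^{(m)}_\mu$ is bounded on $\Sigma(\delta/4)$ by (\ref{Hk}). For $x\in\Sigma$, the function
\[
\mu\mapsto H_\mu^{(m)}(S_\mu x)-H_\mu^{(m)}(x)
\]
is therefore holomorphic and bounded in the disk $|\mu|<\mu_m$. By Lemma \ref{le:log} it is $O(\mu^{m+1})$ at $0$. The Schwarz lemma bounds it by $C3^{-m}$ at $\mu=1/R$.

Put $E_R=RH^{(m)}_{1/R}$. By (\ref{Hk}), its $C^1$-distance from the function $H_1$ associated with $g$ is at most
\[
C\delta R\sum_{k=2}^m\Big(\frac{C_1k}{\delta R}\Big)^k\leq\frac{C'}{\delta R}\sum_{k\geq2}k^24^{2-k}=O(1/w(R)).
\]
Replacing $g$ by $h$ changes $H_1$ in $C^1$, and $S_{1/R}$ in $C^0$, by $O(e^{-cw(R)})$. The total change of $E_R$ in one step is thus $O(R3^{-m}+e^{-cw(R)})$. Since $w(R)/\log R\to\infty$, the result follows with a smaller $c$. \hfill$\Box$

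\begin{theorem}\label{th:upper}
Part (a) of the main theorem holds.
\end{theorem}

\noindent
{\bf Proof.} Suppose that $H_1(x)\leq2R$ and $H_1(S^kx)\geq4R$, with $R$ large. Since $S-Id$ is bounded, a portion of the orbit, divided by $R$, passes from $H_1\leq2$ to $H_1\geq4$ inside $\{1\leq H_1\leq5\}$. Along this portion $E_R$ increases by at least $1$, so $k\geq e^{cw(R)}$.

Apply this with $R=H_1(S^kx)/4$ whenever that number exceeds a threshold depending on $x$. We obtain $w(|S^kx|)\leq C\log k$ for all large $k$. The odd iterates are covered because $|Ty|-|y|$ is bounded. \hfill$\Box$

\medskip
For a smooth table, the error $e_N$ of best approximation of $h$ by functions of order $N$ decays faster than any power of $N$. Lemma \ref{le:weights}, with $v(t)=\max(1,-\log e_{\lfloor t\rfloor})$, shows that the table is in some class $\Cw$. The next result uses a flux argument familiar from Fermi--Ulam models; cf.\ \cite{KO}.

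\begin{corollary}\label{co:measure}
For every table, the set of $x$ with $|T^kx|\to\infty$ has measure zero.
\end{corollary}

\noindent
{\bf Proof.} Let $B_R$ consist of the exterior points with $H_1\leq2R$, together with those for which $2R\leq H_1\leq4R$ and $E_R(x/R)\leq3$. By Proposition \ref{pr:invariant}, the set $B_R\backslash S^{-1}B_R$ has volume $O(R^{2n}e^{-cw(R)})$, which tends to $0$.

Fix a large ball $B$. Let $V$ be the set of escaping points of $B$ that never return to $B$ under $S$. Its iterates are disjoint. Sending each point of $V$ to its last iterate in $B_R$ therefore maps $V$ injectively, and preserving volume, into $B_R\backslash S^{-1}B_R$. So $V$ is null. Every escaping orbit meets such a set $V$ for some ball of integer radius. \hfill$\Box$

\section{Tables with Fast Orbits}

In this section we describe the tables of part (b) and state the two propositions from which it follows. Until the proof of Theorem \ref{th:lower} we work in $\RR^4=\CC^2$.

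Suppose that $h$ is even. Put $H(z)=2h(Jz)$, $X=-J\nabla H$ and $F=-T$, so that $|F^kx|=|T^kx|$. By (\ref{def:T}), the rescaled map $F_\e(x)=\e F(x/\e)$ is the implicit midpoint rule:
\begin{equation}\label{midpoint}
x=z-\tfrac\e2X(z),\qquad F_\e x=z+\tfrac\e2X(z).
\end{equation}
For $\lambda=\frac12\om(x,dx)$, this formula and Euler's identity give
\begin{equation}\label{exact}
F_\e^*\lambda-\lambda=dW,\qquad W(x)=-\tfrac\e2H(z).
\end{equation}
At {\it stage $j$} we take
\[
R=2^j,\qquad \e=1/R,\qquad G=F_\e^{\,R}.
\]
The expansion $F_\e=Id+\e X+O(\e^2)$ holds with derivatives on compact subsets of $\RR^4\backslash\{0\}$. The usual convergence estimate for one-step methods, applied to jets, shows that $G$ tends to the time-one map of $X$ as $j\to\infty$, with all derivatives. In any given $C^l$ norm the convergence is uniform for $H$ near a fixed function in a sufficiently high norm.

Let $\Gamma$ be the group of the four maps $(z_1,z_2)\mapsto(\pm z_1,\pm z_2)$, and let $\Lambda=\{z_2=0\}$. Denote by $\V$ the space of smooth, $\Gamma$-invariant functions, homogeneous of degree one, that vanish on $\Lambda$. Their gradients also vanish on $\Lambda$. We consider $H\in|z|+\V$. Then $\Lambda$ is invariant, and in the coordinates $p=(\vp,r)$, $z_1=re^{-i\vp}$, we have $\lambda|_\Lambda=\frac12r^2d\vp$ and
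\[
F_\e(\vp,r)=(\vp+\alpha(r),r),\qquad\alpha(r)=2\arcsin\frac{\e}{2r}.
\]
So $f=G|_\Lambda$ does not depend on $H$, and
\begin{equation}\label{twist}
f(\vp,r)=(\vp+\nu(r),r),\qquad\nu=R\alpha,\qquad\nu'(r)\leq-r^{-2}.
\end{equation}
We use the same notation on the universal cover, where $\vp\in\RR$. The circle $\gamma=\{r=1\}\subset\Lambda$ is a closed orbit of $X$.

\begin{lemma}\label{le:model}
There are functions $H_0\in|z|+\V$ of finite order, arbitrarily $C^\infty$-close to $|z|$, for which $\gamma$ is hyperbolic with positive multipliers and has a homoclinic orbit $\zeta$ that is transverse in $\{H_0=1\}$.
\end{lemma}

We fix such an $H_0$. The next lemma collects what we need from the theory of normally hyperbolic manifolds. Both lemmas are proved in Appendix \ref{B}. Let $\Omega=[-2,2]\times[\frac23,3]$, a rectangle in the universal cover.

\begin{lemma}\label{le:geometry}
There are an integer $q$, a convex $C^q$-neighborhood $\U$ of $H_0$ in $|z|+\V$, and constants $b,\vartheta\in(0,1)$ such that the following hold, with uniform constants, for $H\in\U$ and large $j$.
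\begin{enumerate}
\item[(a)] Near $\{\frac14\leq r\leq4\}\subset\Lambda$ there are coordinates $(p,s,u)$, $|s|,|u|\leq b$, equal to $(p,0,0)$ on $\Lambda$, in which
\[
G(p,s,u)=(f(p)+suN_1,\ sN_2,\ uN_3),\qquad|N_2|\leq\vartheta,\quad|N_3|\geq\vartheta^{-1}.
\]
\item[(b)] There are maps $x(p)$ and $\sigma(p)$ on $\Omega$, with values in $\RR^4$ and in the cover of $\Lambda$, that commute with $F_\e$ and satisfy
\begin{equation}\label{homoclinic}
G^{-k}x(p)-f^{-k}(p)\to0,\qquad G^kx(p)-f^k\sigma(p)\to0
\end{equation}
exponentially as $k\to\infty$. As $\U$ shrinks and $j\to\infty$, they tend in $C^1$ to $r\zeta(\vp)$ and to a translation $(\vp,r)\mapsto(\vp+{\rm const},r)$.
\item[(c)] For $H+tP\in\U$ with $P\in\V$ and $\|P\|_{C^q}\leq1$, the maps $x$ and $\sigma$ are bounded in $C^3$ as functions of $(p,t)$. The convergence (\ref{homoclinic}) is exponential for the first derivatives in $(p,t)$ as well.
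\item[(d)] Given $k$, a point $p$ with $\frac12\leq r\leq3$, and $|s|,|u|\leq b$, there is a unique $G$-orbit of length $k$ in the chart that starts at a point $(p,s,\widetilde u)$ and ends at a point $(\widetilde p,\widetilde s,u)$. It depends continuously on $(p,s,u)$, and
\[
|\widetilde u|+|\widetilde s|+|\widetilde p-f^k(p)|\leq Ck^2\vartheta^k.
\]
\item[(e)] There are $m$, $b'>0$, $B$ and a Lipschitz map $\Psi=(\Psi_\vp,\Psi_r,\Psi_s,\Psi_u)$ of $(p,s,u')\in\Omega\times[-b',b']^2$ such that
\[
G^m(p,s,\Psi_u)=(\Psi_\vp,\Psi_r,\Psi_s,u'),\qquad|\Psi_\vp|<B,\quad|\Psi_s|,|\Psi_u|<b,
\]
and $\Psi_r(p,0,0)=r(\sigma(p))$. The same holds if the image point is divided by $2$ and written in the coordinates of stage $j+1$; in that case $\Psi_r(p,0,0)=\frac12r(\sigma(p))$.
\end{enumerate}
\end{lemma}

The map $\sigma$ is the scattering map of \cite{DLS}. The quantity of interest is the radial gain in one homoclinic excursion,
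\[
D_j(\vp,r)=r(\sigma(\vp,r))-r.
\]
It has period $\alpha(r)$ in $\vp$. By (b) we may assume that it is as small in $C^1$ as we please; in particular, its Lipschitz constant is at most $1$.

We now choose the table at random. Let $A$ be a large even integer, to be fixed in Lemma \ref{le:kernel}. Let $\PP_j$ be the space of $P\in\V$ of order at most $A2^j$, with the norm of $L^2(S^3)$. Its dimension is $O(R^4)$, and $\|P\|_{C^l}\leq C_lR^{l+2}\|P\|_{L^2}$ on $\PP_j$ by the Bernstein and Nikol'skii inequalities. Let $P_j$, $j\geq j_1$, be independent, with $P_j$ uniformly distributed in the ball of radius $e^{-w(2^j)}$ in $\PP_j$. Put
\begin{equation}\label{random}
H=H_0+\sum_{j\geq j_1}P_j.
\end{equation}
For $j_1$ large, every such $H$ lies in $\U$ and in any prescribed $C^\infty$-neighborhood of $H_0$. By Lemma \ref{le:approx}(b) it defines a table of class $\Cw$.

\begin{proposition}\label{pr:splitting}
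Almost surely, for all large $j$ and all $r\in[1,2]$, the function $D_j(\cdot,r)$ has a zero in $[0,1]$ and takes a value at least $e^{-3w(2^j)}$ there.
\end{proposition}

\begin{proposition}\label{pr:orbit}
Let $H\in\U$, and let $\eta_j>0$ be nonincreasing with limit $0$. Suppose that, for all large $j$ and all $r\in[1,2]$, the function $D_j(\cdot,r)$ has a zero in $[0,1]$ and takes a value at least $\eta_j$ there. Then there are a point $x$ and increasing times $t_j$ such that, for all large $j$,
\[
t_{j+1}-t_j\leq C2^j\eta_j^{-2}\qquad\hbox{and}\qquad C^{-1}2^j\leq|T^kx|\leq C2^j\quad\hbox{for }t_j\leq k\leq t_{j+1}.
\]
\end{proposition}

\begin{theorem}\label{th:lower}
Part (b) of the main theorem holds.
\end{theorem}

\noindent
{\bf Proof.} Let $n=2$. Choose $H$ satisfying the conclusion of Proposition \ref{pr:splitting}, and apply Proposition \ref{pr:orbit} with $\eta_j=e^{-3w(2^j)}$. For large $j$ we get $t_{j+1}\leq e^{7w(2^j)}$. So for $t_j\leq k\leq t_{j+1}$,
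\[
\log k\leq7w(2^j)\leq7C\,w(|T^kx|).
\]

For $n>2$, extend the restrictions to $S^3$ of $H_0$ and of the $P_j$ harmonically to the unit ball of $\RR^4$. The extensions are polynomials with the same bounds for their degrees and sup norms. Let $Q$ be their sum, and define
\[
\widehat H(z,z')=|(z,z')|\ Q\big(z/|(z,z')|\big),\qquad(z,z')\in\CC^2\times\CC^{n-2}.
\]
This function is even and $C^\infty$-close to the Euclidean norm. By Lemma \ref{le:approx}(b) it defines a table of class $\Cw$. It is also even in $z'$, and equals $H$ when $z'=0$. By (\ref{midpoint}), the subspace $\{z'=0\}$ is invariant and carries the dynamics just described. \hfill$\Box$

\begin{corollary}\label{co:smooth}
For every table and every orbit, $|T^kx|\leq k^{o(1)}$. Conversely, for every positive sequence $b_k\leq k^{o(1)}$ and every $n\geq2$, some table in $\RR^{2n}$ has an orbit with $|T^kx|\geq b_k$ for all large $k$.
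\end{corollary}

\noindent
{\bf Proof.} The first statement follows from Theorem \ref{th:upper}, since the table is in some $\Cw$ and $w(t)/\log t\to\infty$. For the second we may assume that $b_k\to\infty$. The function $v(t)=\inf\{\log k:k\geq3,\ b_k\geq t\}$ satisfies $v(t)/\log t\to\infty$ and $v(b_k)\leq\log k$. Lemma \ref{le:weights} gives a weight with $w(b_k)=o(\log k)$, and Theorem \ref{th:lower} applies. \hfill$\Box$

\section{Proof of the Splitting Estimate (Proposition \ref{pr:splitting})}

We fix a large $j$ and $r\in[1,2]$, and abbreviate $\alpha=\alpha(r)$ and $D=D_j(\cdot,r)$. Write $\sigma(\vp,r)=(\vp_+(\vp),r_+(\vp))$, so that $D=r_+-r$ and $\del_\vp\vp_+$ is close to $1$. The area between a circle and its image is measured by
\[
\Theta(\vp)=\int_0^\vp\tfrac12(r_+^2-r^2)\,d\vp_+.
\]
The first two lemmas are versions of the exactness and the first-variation formula for the scattering map in \cite{DLS}. We include their proofs.

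\begin{lemma}\label{le:flux}
The function $D$ has a zero. If $\max|D|\geq\tau$, where $0<\tau\leq\alpha$, then $\max D\geq\tau^2$.
\end{lemma}

\noindent
{\bf Proof.} For an arc $\beta$ from a point $y$ to $F_\e y$, let $I(\beta)=\int_\beta\lambda-W(y)$. By (\ref{exact}), $I(F_\e\beta)=I(\beta)$. Take $\vp_0\in[0,\alpha]$ and $\beta_0=[\vp_0,\vp_0+\alpha]\times\{r\}$. Iterating the arc $x(\beta_0)$ backward and forward, and using Lemma \ref{le:geometry}(b),(c), we find
\[
I(\beta_0)=I(x(\beta_0))=I(\sigma\beta_0).
\]
On $\Lambda$, the function $W$ depends only on the radius $\rho$, and $W'(\rho)=\frac12\rho^2\alpha'(\rho)$. Along $\sigma\beta_0$, the angle increases by $\alpha(r_+(\vp_0))$. The equality of actions therefore reads
\begin{equation}\label{flux}
\Theta(\vp_0+\alpha)-\Theta(\vp_0)=\int_r^{r_+(\vp_0)}\tfrac12(\rho^2-r^2)\,\alpha'(\rho)\,d\rho=O\big(\e D(\vp_0)^2\big).
\end{equation}
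Suppose $D$ has no zero, and let $\vp_0$ minimize $|D|$. Then the left side of (\ref{flux}) has modulus at least $c\e|D(\vp_0)|$. This is impossible, because $D$ is small.

So we may take $D(\vp_0)=0$, and (\ref{flux}) says that $D$ has mean zero over a period with respect to a density lying between $\frac12$ and $3$. If $\max|D|\geq\tau$, the Lipschitz bound shows that the integral of $|D|$ over a period is at least $\tau^2/2$. Hence $3\alpha\max D\geq\tau^2/8$, and $24\alpha\leq1$ for large $j$. \hfill$\Box$

\medskip
Let $z_k(\vp)$ be the midpoint of $F_\e^kx(\vp,r)$ and $F_\e^{k+1}x(\vp,r)$. For $P\in\V$, define
\[
L_P(\vp)=\sum_{k\in{\mathbb Z}}P(z_k(\vp)).
\]
The series converges, since the $z_k$ approach $\Lambda$ exponentially.

\begin{lemma}\label{le:variation}
For the family $H+tP$ and $\vp\in[0,1]$, we have at $t=0$
\[
\del_t\Theta(\vp)=-\e\big(L_P(\vp)-L_P(0)\big)+O\big(\|P\|_{C^q}\max|D|\big).
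\]
\end{lemma}

\noindent
{\bf Proof.} Let $x_k=F_\e^kx(\vp,r)$, regarded as a function of $(t,\vp)$. Differentiating (\ref{midpoint}) and using the symmetry of $D^2H$, we obtain
\[
\om(\del_tx_{k+1},\del_\vp x_{k+1})-\om(\del_tx_k,\del_\vp x_k)=-\e\,\del_\vp\big[P(z_k)\big].
\]
Sum over $-lR\leq k<lR$ and let $l\to\infty$. Recall that $f$ preserves area, does not depend on $t$, and has iterates whose derivatives grow linearly. By Lemma \ref{le:geometry}(c), the term at the lower end tends to $0$ and the term at the upper end tends to $\om(\del_t\sigma,\del_\vp\sigma)$, uniformly in $\vp$. Thus
\[
\int_0^\vp\om(\del_t\sigma,\del_\vp\sigma)\,d\vp=-\e\big(L_P(\vp)-L_P(0)\big).
\]
An integration by parts shows that $\del_t\Theta(\vp)$ equals the left side plus $\big[\frac12(r_+^2-r^2)\del_t\vp_+\big]_0^\vp$. This last term has the stated size. \hfill$\Box$

\medskip
Consecutive points of the homoclinic orbit are about $1/R$ apart, so a polynomial of degree comparable to $R$ can single out one of them. This is the reason that the bounds in (a) and (b) of the main theorem match. Let $\vp_a=a\alpha/5$ for $a=0,\dots,4$, and define
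\[
\LL:\PP_j\to\RR^4,\qquad\LL P=\big(L_P(\vp_a)-L_P(\vp_0)\big)_{a=1}^4.
\]

\begin{lemma}\label{le:kernel}
If $\U$ is small enough and $A$ is large enough, then $\LL$ has a right inverse that is bounded uniformly in $H\in\U$, $r\in[1,2]$ and large $j$.
\end{lemma}

\noindent
{\bf Proof.} We first locate the directions $\theta_{a,k}=z_k(\vp_a)/|z_k(\vp_a)|$. The orbit $\zeta$ is not periodic, and it is not contained in either coordinate plane. So no element of $\Gamma$ other than the identity maps it to itself: such an involution would act on it by a time shift, which would have to be zero. Hence $\zeta/|\zeta|$ is an injective, regular curve in $S^3/\Gamma$. It is disjoint from $\Lambda$ and tends to $\Lambda$ at both ends.

For $|k|\e\leq\frac12$ we have $z_k(\vp_a)=z_0(\vp_a+k\alpha)$, and $z_0$ is $C^1$-close to $r\zeta$. On any bounded range of $k\e$, the orbit is close to $r\zeta$. For large $|k|\e$, it is close to $\Lambda$. Therefore, if $\U$ is small and $j$ is large, there is $c>0$ such that
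\begin{equation}\label{separation}
{\rm dist}(\theta_{a',k},\Gamma\theta_{a,0})\geq c\min\big(1,\ \e|5k+a'-a|\big).
\end{equation}
Moreover, $\theta_{a,0}$ is at distance at least $c$ from $\Lambda$ and from the other points of $\Gamma\theta_{a,0}$. Writing $\theta^{(2)}$ for the second complex component, (\ref{homoclinic}) also gives $\sum_k|\theta_{a',k}^{(2)}|^2\leq C/\e$.

Let $M=AR/2$, and consider the Fej\'er kernel
\[
Q(\cos d)=\Big(\frac{\sin Md}{M\sin d}\Big)^2.
\]
This is an even polynomial of degree $2M-2$, with $Q(\pm1)=1$ and $0\leq Q(\cos d)\leq(M\sin d)^{-2}$. Let $\iota(z_1,z_2)=(z_1,-z_2)$. For $a=1,\dots,4$, define $P^a\in\PP_j$ on the sphere by
\[
P^a(\theta)=|\theta^{(2)}|^2\big[Q(\langle\theta,\theta_{a,0}\rangle)+Q(\langle\theta,\iota\theta_{a,0}\rangle)\big].
\]
These functions are uniformly bounded, and $P^a(z_0(\vp_a))\geq c'>0$, with $c'$ independent of $A$. By (\ref{separation}), all the other terms in the five sums $L_{P^a}(\vp_{a'})$ add up to at most
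\[
\sum_{i\neq0}\frac{C}{(M\e i)^2}+\frac{C}{\e M^2}\leq\frac{C'}{A^2}.
\]
For large $A$ the matrix with columns $\LL P^a$ is thus diagonally dominant, with bounded inverse. \hfill$\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{pr:splitting}.} Let $\rho=e^{-w(R)}$ and $\tau=\rho^{3/2}$. Below, $R^C$ denotes a fixed power of $R$ that may change from line to line. Condition on all $P_i$ with $i\neq j$. For a given $r$, call $P_j$ {\it bad} if $\max_{[0,1]}|D_j(\cdot,r)|\leq2\tau$.

Suppose that some $P_*$ is bad, and form $\LL$ using the corresponding $H$. If $P$ is also bad, then $\Theta(\vp_a)=O(\tau)$ for both choices. Also $\|P-P_*\|_{C^q}\leq R^C\rho$. Taylor's formula along the segment from $P_*$ to $P$, with Lemma \ref{le:geometry}(c) and Lemma \ref{le:variation}, gives
\[
\e\,|\LL(P-P_*)|\leq R^C(\tau+\tau\rho+\rho^2),\qquad\hbox{so}\qquad|\LL(P-P_*)|\leq R^C\tau.
\]
By Lemma \ref{le:kernel}, the orthogonal projection of the bad set to the four-dimensional space $(\ker\LL)^\perp$ lies in a ball of radius $R^C\tau$. The projection of the uniform distribution on a $d$-dimensional ball of radius $\rho$ to four dimensions has density at most $d^2\rho^{-4}$. So $P_j$ is bad with probability at most
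\[
R^C(\tau/\rho)^4=R^C\rho^2.
\]

Now let $r$ run over a $\tau$-net in $[1,2]$ with at most $2/\tau$ points. If $\max|D_j(\cdot,r)|\leq\tau$ for some $r\in[1,2]$, then $P_j$ is bad for a point of the net. This event has probability at most $R^C\rho^{1/2}$. These bounds are summable over $j$, because $w(R)/\log R\to\infty$. By the Borel--Cantelli lemma, almost surely $\max|D_j(\cdot,r)|>\tau$ for all large $j$ and all $r\in[1,2]$. Lemma \ref{le:flux} completes the proof, since $\tau^2=e^{-3w(R)}$. \hfill$\Box$

\section{Proof of the Existence of Fast Orbits (Proposition \ref{pr:orbit})}

The orbit will consist of long passages near $\Lambda$, given by Lemma \ref{le:geometry}(d), joined by homoclinic excursions, given by Lemma \ref{le:geometry}(e). In a passage, the twist lets us select the exit angle by a small change of the radius. In an excursion, the exit angle selects the radial gain. We make all these selections at once by the Poincar\'e--Miranda theorem \cite{Ku}: a continuous map from a box in $\RR^N$ to $\RR^N$ has a zero if, for each $i$, its $i$-th component takes opposite signs on the two faces perpendicular to the $i$-th axis.

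\medskip\noindent
{\bf Proof of Proposition \ref{pr:orbit}.} For each large $j$, put
\[
d_j=\frac{\eta_j}{100},\qquad\Delta_j=\frac1{\lceil2/\eta_j\rceil}\in[25d_j,50d_j],\qquad k_j=\Big\lceil\frac{9(B+6)}{d_j}\Big\rceil.
\]
Stage $j$ consists of $1/\Delta_j$ passages of length $k_j$, with target radii $1,1+\Delta_j,\dots,2-\Delta_j$. The next target, $2$, is the first target of stage $j+1$ in the scale of that stage. We start at a stage so large that the errors $Ck_j^2\vartheta^{k_j}$ in Lemma \ref{le:geometry}(d) are smaller than $b'$ and negligible compared with $d_j$.

Number all the passages consecutively by $i=0,1,\dots$. Let passage $i$ belong to stage $j$ and have target $r_i^*$. By hypothesis there are $\psi_i^0,\psi_i^+\in[0,1]$ with
\[
D_j(\psi_i^0,r_i^*)=0,\qquad D_j(\psi_i^+,r_i^*)\geq100d_j.
\]
Choose an integer $l_i$ with $|k_j\nu(r_i^*)-2\pi l_i|\leq\pi$. The unknowns attached to passage $i$ are
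\[
|\vp_i|\leq B,\qquad|r_i-r_i^*|\leq d_j,\qquad|s_i|,|u_i|\leq b,\qquad\psi_i\ \hbox{between $\psi_i^0$ and $\psi_i^+$}.
\]
Lemma \ref{le:geometry}(d) provides an orbit of length $k_j$ from $(\vp_i,r_i,s_i,\widetilde u_i)$ to $(\widetilde\vp_i,\widetilde r_i,\widetilde s_i,u_i)$. The quantities with tildes are continuous functions of the unknowns. By Lemma \ref{le:geometry}(e), the passages join into a single orbit if
\begin{align}
\widetilde\vp_i-2\pi l_i-\psi_i&=0,\label{eq:angle}\\
\Psi(\psi_i,\widetilde r_i,\widetilde s_i,\widetilde u_{i+1})-(\vp_{i+1},r_{i+1},s_{i+1},u_i)&=0.\label{eq:jump}
\end{align}
After the last passage of a stage we use the second version of $\Psi$.

Consider first the passages $0\leq i\leq N$. Freeze $\vp_0$, $s_0$, $u_N$ and $\psi_N$, and impose (\ref{eq:angle}) for $i\leq N$ and (\ref{eq:jump}) for $i<N$. We pair the equations with the remaining unknowns as follows.

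Equation (\ref{eq:angle}) is paired with $r_i$. Its left side is $k_j\nu(r_i)-k_j\nu(r_i^*)$ plus a term of modulus less than $B+6$. By (\ref{twist}), the first expression has modulus at least $k_jd_j/9\geq B+6$ on the faces $r_i=r_i^*\pm d_j$, with opposite signs.

The $\vp$, $s$ and $u$ components of (\ref{eq:jump}) are paired with $\vp_{i+1}$, $s_{i+1}$ and $u_i$. The signs on opposite faces differ because $|\Psi_\vp|<B$ and $|\Psi_s|,|\Psi_u|<b$.

The $r$ component of (\ref{eq:jump}) is paired with $\psi_i$. We multiply it by $2$ at the end of a stage, so that it is always expressed in the scale of stage $j$. In that scale, $\Psi_r$ is within $3d_j$ of $r_i^*+D_j(\psi_i,r_i^*)$, and $r_{i+1}$ is within $2d_j$ of $r_i^*+\Delta_j$. This component is therefore at most $5d_j-\Delta_j<0$ when $\psi_i=\psi_i^0$, and at least $95d_j-\Delta_j>0$ when $\psi_i=\psi_i^+$.

So the finite system has a solution for every $N$. The unknowns lie in compact intervals and each equation involves finitely many of them. A diagonal argument gives a solution of the infinite system, and hence an orbit.

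During stage $j$, the rescaled orbit stays in a fixed shell. The stage has at most $4/\eta_j$ passages. Each, together with the following excursion, takes $k_j+m=O(1/\eta_j)$ steps of $G$, and each step of $G$ is $2^j$ steps of $F$. This gives both assertions. \hfill$\Box$

\appendix
\section{Proofs of Lemmas \ref{le:weights} and \ref{le:approx}}\label{A}

\noindent
{\bf Proof of Lemma \ref{le:weights}.} Replacing $v$ by $\min(v,t)$, we may assume that $v$ is finite. Let
\[
v_1(t)=\sqrt{v(t)\log(et)},\qquad w(t)=\inf_{s\geq1}v_1(s)\max(1,t/s).
\]
Then $w\geq1$ is nondecreasing, $w(t)/t$ is nonincreasing, and $w\leq v_1=o(v)$. Given $M$, choose $s_0\geq e$ so that $v_1(s)\geq M\log s$ for $s\geq s_0$. For $t\geq s_0$, the terms with $s\geq s_0$ in the infimum are at least $M\log t$, and the others are at least $t/s_0$. Hence $w(t)/\log t\to\infty$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Lemma \ref{le:approx}.} (a) By telescoping, $h=\sum_{l\geq0}h_l$, where $h_l$ has order at most $2^l$ and $\|h_l\|_{C^0}\leq Ce^{-cw(2^l)}$. For $x\in\Sigma(\delta)$ with $\delta$ small, we can write
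\[
x/\sqrt{x\cdot x}=u\cosh t+iv\sinh t,
\]
with $u,v$ real and orthonormal and $|t|\leq C\delta$. On the great circle through $u$ and $v$, the function $h_l$ is a trigonometric polynomial of degree at most $2^l$. Hence $|h_l(x)|\leq Ce^{C2^l\delta}\|h_l\|_{C^0}$.

Enlarge $\delta$ by a small multiple of $2^{-l}$ and use Cauchy's inequality. The first two derivatives of $h_l$ on $\Sigma(\delta)$ are then bounded by $C4^le^{C2^l\delta-cw(2^l)}$. Now take $g=\sum_{2^l\leq R}h_l$. For these $l$ we have $2^l\delta\leq\kappa w(2^l)$, so the bounds are summable, uniformly in $R$, if $\kappa$ is small. The same bounds with $\delta=0$ give $\|h-g\|_{C^2}\leq Me^{-cw(R)/2}$.

(b) By Bernstein's inequality, $\|P_j\|_{C^l}\leq C_l2^{(C+l)j}e^{-w(2^j)}$, which is summable in $j$. The terms with $A2^j>N$ have total sup norm at most $Ce^{-w(N/A)/2}\leq Ce^{-w(N)/(2A)}$. \hfill$\Box$

\section{Proofs of Lemmas \ref{le:model} and \ref{le:geometry}}\label{B}

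\noindent
{\bf Proof of Lemma \ref{le:model}.} Let $(y_1,y_2,y_3)\in S^2$ be the Hopf map,
\[
y_1+iy_2=2z_1\bar z_2/|z|^2,\qquad y_3=(|z_1|^2-|z_2|^2)/|z|^2.
\]
Put $e=y_1^2+y_3-1$ and $H_*=|z|(1+ae)$, with $a>0$ small. Then $H_*\in|z|+\V$. Its flow conserves $|z|$, commutes with the rotations $z\mapsto e^{i\chi}z$, and projects to a constant multiple of the Hamiltonian flow of $e$ on $S^2$. The pole $y_3=1$ is a nondegenerate saddle of $e$, so $\gamma$ is hyperbolic with positive multipliers. The level $e=0$ is the figure eight
\[
y_3=1-y_1^2,\qquad y_2^2=y_1^2(1-y_1^2).
\]

The part of $S^3$ above the loop $y_1>0$ is a cylinder filled with homoclinic orbits $e^{i\chi}\zeta_*(t)$, and $(t,\chi)$ are coordinates on it. The map $-Id$ acts by $\chi\mapsto\chi+\pi$, while $z_2\mapsto-z_2$ exchanges the two loops. So there is $P\in\V$, vanishing near $\Lambda$, that equals $\beta(t)\cos2\chi$ on this cylinder, where $\beta$ is a bump function of integral one. Its Melnikov potential is
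\[
\int P(e^{i\chi}\zeta_*(t))\,dt=\cos2\chi.
\]
By the Poincar\'e--Melnikov theorem (see \cite[Chapter 4]{GH}), a nondegenerate critical point of this potential gives a transverse homoclinic orbit for $H_*+a'P$, for all small $a'\neq0$.

Hyperbolicity and transversality are open conditions. On the sphere, $P$ is $|z_2|^2$ times a smooth $\Gamma$-invariant function. Approximating that function by a $\Gamma$-invariant polynomial gives $H_0$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Lemma \ref{le:geometry}.} We use the following form of the invariant manifold theorem \cite{Fe}, \cite{HPS}. Suppose that a smooth map $\Phi$ has a compact invariant manifold, with invariant boundary, whose normal bundle is hyperbolic, and that the tangential derivatives of $\Phi^{\pm k}$ grow at most polynomially. Fix $l$. Then every map close enough to $\Phi$ in a sufficiently high $C^{l'}$ norm, and leaving the same manifold invariant, has local stable and unstable manifolds with invariant strong foliations of class $C^l$. These tend in $C^l$ to those of $\Phi$ as the map tends to $\Phi$. We apply this, with $l$ large, to the time-one map $\Phi$ of $H_0$ on an annulus in $\Lambda$ slightly larger than $\{\frac14\leq r\leq4\}$. A parameter $t$ is included as an additional variable that the map leaves fixed.

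(a) The stable and unstable line bundles are trivial, since the multipliers are positive. Choose $C^4$ coordinates in which the two manifolds are $\{u=0\}$ and $\{s=0\}$, and their leaves are given by $p={\rm const}$. Invariance forces the stated form of $G$. The bounds on $N_2$ and $N_3$ hold for small $b$ if $s,u$ are adapted to the Floquet solutions along $\gamma$.

(b) Parameterize $\zeta$ so that it is in phase with $\gamma$ as $t\to-\infty$. Shift the parameter by a multiple of $2\pi$ so that, for $(\vp,r)\in\Omega$, the point $r\zeta(\vp)$ lies in the local unstable manifold, with $|u|<b/2$. By homogeneity, it lies on the unstable leaf of $(\vp,r)$ and on the stable leaf of $(\vp+{\rm const},r)$. Since $\zeta$ is a transverse homoclinic orbit, that unstable leaf is transverse to the three-dimensional stable manifold of $\Lambda$.

The implicit function theorem continues this intersection to $G$. This defines $x(p)$, and $\sigma(p)$ is the base point of its stable leaf. The map $F_\e$ is close to the identity and commutes with $G$, so it takes leaves to leaves. By local uniqueness of the intersection, it commutes with $x$ and $\sigma$.

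(c) The $C^3$ bounds come from the same use of the implicit function theorem. On $\{u=0\}$ the dynamics is $p_{k+1}=f(p_k)$, $s_{k+1}=s_kN_2$. The first derivatives of $p_k$ are $O(k)$ and $s_k=O(\vartheta^k)$. Differentiating the recursion shows that the first derivatives of $s_k$ are $O(k^2\vartheta^k)$. The same argument applies to $G^{-1}$ on $\{s=0\}$.

(d) This is the usual boundary value problem near a saddle; cf.\ \cite{GT}. Along any orbit of length $k$ in the chart,
\[
|s_i|\leq b\vartheta^i,\qquad|u_i|\leq b\vartheta^{k-i}.
\]
So the term $suN_1$ is $O(b^2\vartheta^k)$ at each step. As $f$ is a shear, this gives the stated estimate, and keeps $r$ inside the chart.

Choose a norm on the $p$ variables in which $\|Df\|\leq\vartheta^{-1/2}$. For small $b$, the cone $|dp|+|ds|\leq|du|$ is invariant under $DG$, and its $u$ component is expanded. Hence the part of the segment $\{p,s\ {\rm fixed}\}$ that stays in the chart for $k$ steps is mapped onto a graph over $|u|\leq b$. This proves existence, uniqueness and continuity.

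(e) Choose $m$ so that $G^mx(p)$ lies in the local stable manifold, with $|s|<b/2$. By the transversality in (b), the $u$ coordinate of $G^m(p,s,u)$ has nonzero $u$-derivative at $x(p)$. We may therefore solve for $u$ in terms of $(p,s,u')$, which defines $\Psi$. At $s=u'=0$ the base point of the image is $f^m\sigma(p)$, whose radius is $r(\sigma(p))$.

Finally, the map $G$ of stage $j+1$ is $x\mapsto\frac12G^2(2x)$, where $G$ is the map of stage $j$. The two stages thus have the same stable manifold and the same leaves, up to scaling. After increasing $m$ if necessary, the same argument gives the second version of $\Psi$. \hfill$\Box$

\end{document}
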